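# All-Pairs Shortest Paths with Õ(mn) Work and Polylogarithmic Depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic parallel algorithm that, for a directed graph with n vertices, m edges and arbitrary real weights, computes all-pairs shortest paths or detects a negative cycle. It uses Õ(mn) work and O(log³ n) depth. For m = Õ(n) the work is optimal up to logarithmic factors. Previous polylogarithmic-depth algorithms needed dense matrix products in the worst case, even for single-source reachability in sparse graphs. We also obtain a near-linear strongly polynomial algorithm for minimum mean cycles in planar digraphs.

## 1. Introduction

Johnson's algorithm [Joh77] solves all-pairs shortest paths (APSP) sequentially in Õ(mn) time. Here Õ hides polylogarithmic factors in n, and in such bounds we assume m ≥ n. Can the same work be achieved in polylogarithmic depth?

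The classical low-depth method, repeated matrix squaring, gains nothing from sparsity because the matrices fill in. This is known as the *transitive closure bottleneck* [KK90]. Ullman and Yannakakis [UY91] reached Õ(mn) work for transitive closure, but only with polynomial depth. Karczmarz and Sankowski [KS21] point out that the polylogarithmic-depth APSP algorithms are work-efficient only on dense graphs.

### Previous results

Below, D is a free parameter, N ≤ n² is the number of reachable pairs, and ω is the matrix multiplication exponent. A recent preprint gives ω ≤ 9/4 [Ope26].

| Problem | Work | Depth | Source |
|---|---|---|---|
| APSP, real weights | Õ(n³) | polylog | repeated squaring |
| Transitive closure | n^{ω+o(1)} | polylog | repeated squaring |
| Transitive closure | Õ(mn + n³/D²) | Õ(D) | [UY91] |
| One source, real weights | Õ(mn + n³/D³) | Õ(D) | [BHK17] |
| APSP, real weights | Õ(mn + n³/D³) | Õ(D) | [KS21] |
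| One source, nonnegative reals | m^{1+o(1)} + n^{3+o(1)}/D² | Õ(D) | [HLLZ26a] |
| One source, reachability | Õ(N^{ω/2}) | polylog | [KP26] |
| **APSP, real weights** | **Õ(mn)** | **O(log³ n)** | **this paper** |

For m = O(n), the best depth for APSP with Õ(n²) work was Õ(n^{1/3}). The best worst-case work at polylogarithmic depth was n^{9/4+o(1)}, even for reachability from one source.

Two other lines of work do not close this gap. Shortcut-based single-source algorithms [JLS19, ABGS26] have near-linear work but polynomial depth. Truly subcubic APSP [AV26] improves dense min-plus products, but these remain at least as hard as dense Boolean products.

### New results

We use the CREW PRAM. Real weights are only added and compared, except in the ratio problems, which use all four arithmetic operations.

**Theorem 1.** There is a deterministic algorithm that, given a real-weighted digraph, either correctly reports that it has a negative cycle or computes all distances and a shortest-path tree from every vertex. It has work O(mn log² n + n² log³ n) and depth O(log³ n).

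For m = Õ(n) this matches the output size up to logarithmic factors. For transitive closure, and even for single-source reachability, it improves the best worst-case work at polylogarithmic depth whenever m ≤ n^{5/4−ε}.

The algorithm accesses the edges only through *relaxations*, that is, single Bellman–Ford steps (defined in Section 2). It needs O(log² n) of them per source.

**Theorem 2.** If a relaxation on G can be performed with work R and depth Δ, then the output of Theorem 1 can be computed with work O(nR log² n + n² log³ n) and depth O(Δ log² n + log³ n).

With fewer sources there is a tradeoff.

**Theorem 3.** Let 1 ≤ k ≤ n. In an unweighted digraph, exact distances from any set of at most k sources can be computed with Õ(km) work and Õ(n/k) depth, with high probability.

Section 5 gives applications to minimum ratio cycles and planar graphs.

### Techniques

The design resembles Schneider's k-source algorithm for the distributed HYBRID model [Sch23], which has two parts.

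1. Build a single-source routine that runs for polylogarithmically many rounds. The edges are handled by local operations, and the rest is a parallel computation on only Õ(n) words.
2. Run one copy per source, in lockstep, on a sampled *skeleton* [UY91] whose density is tuned to the number of sources. Local exploration bridges the gaps between skeleton vertices.

Schneider's routine is approximate and needs an undirected graph. No stand-alone routine of this kind is known for exact directed distances. Our observation is that lockstep copies need not be independent. If each copy can read the partial trees of the others, it can double its range with O(log n) local steps and Õ(n) further work.

To do this we adapt a device of Augustine, Hinnenthal, Kuhn, Scheideler and Schneider [AHK+20]. Their exact HYBRID algorithm spreads distance labels through locally known trees by recursively splitting the trees, and each vertex keeps only its best offer. There the trees are learned through unlimited local bandwidth, one hop per round. Here each phase builds the trees for the next, so their range grows exponentially.

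## 2. Preliminaries

Let G = (V,E,w) with V = {1,…,n} and n ≥ 2. Among parallel edges only the lightest matters. Put L = ⌊log₂ n⌋.

We use the following standard primitives [JaJ92]. Sorting n items, and finding roots and subtree sizes in an n-vertex rooted forest, take O(n log n) work and O(log n) depth. The minima of consecutive segments of an array take linear work and logarithmic depth.

**Lengths.** The *length* of a walk W is the pair ℓ(W) = (w(W), |W|), where |W| is its number of edges. Lengths are added coordinatewise and compared lexicographically. We write 0 for (0,0).

Suppose G has no negative cycle. Then every nonempty closed walk has positive length. Let d(s,t) be the minimum length of an s–t walk, or ∞ if there is none. A walk attaining it is called *optimal*. Optimal walks are simple paths, and their subpaths are optimal. The first coordinate of d(s,t) is the usual distance. We call the second coordinate hop(s,t). It is at most n−1 when t is reachable from s, and ∞ otherwise.

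**Labels and relaxations.** A *label* is either ∞ or a pair (a,i), where a is a length and i is an integer *tag*. Labels are compared first by length and then by tag. Adding a length to a label leaves its tag unchanged. A *relaxation* takes a vector z of labels and returns the vector

$$\mathrm{Relax}(z)(u)=\min_{xu\in E}\bigl(z(x)+\ell(xu)\bigr).$$

Once the edges are sorted by head, this takes O(m+n) work and O(log n) depth.

**Trees.** A *tree for v* is an out-tree T_v ⊆ G rooted at v, not necessarily spanning. It is stored with the lengths δ_v(u) of its v–u paths. The second coordinate of δ_v(u) is the depth of u in T_v.

When G has no negative cycle, we call T_v *h-correct* if every u with hop(v,u) ≤ h lies in T_v and satisfies δ_v(u) = d(v,u). The tree may also contain other vertices, reached by non-optimal paths.

**Skeletons.** A set S ⊆ V is a *g-skeleton* if, whenever t is reachable from s, some optimal s–t path has a vertex of S among every g consecutive vertices. In particular, V is a 1-skeleton.

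**Centroid decomposition.** A *centroid* of a tree C is a vertex whose removal leaves components of size at most |C|/2, ignoring edge directions. A rooted tree T is decomposed into *pieces* as follows:

- The only level-0 piece is T.
- From each level-j piece we remove one centroid. The remaining components are the level-(j+1) pieces.

Pieces of level j are disjoint and have size at most n/2^j. Hence every vertex of T is the chosen centroid of exactly one piece, whose level is at most L. The *top* of a piece is its vertex closest to the root of T. It is an ancestor of every vertex in the piece.

Let c_j(T,u) be the chosen centroid of the level-j piece containing u. It is undefined if there is no such piece.

**Lemma 4.** The table of all values c_j(T,u) can be computed with O(n log² n) work and O(log² n) depth.

*Proof.* Process the levels in order. In the forest of current pieces, compute all roots and subtree sizes. In a piece C, the vertices whose subtree has more than |C|/2 vertices form a path descending from the top. The last vertex of this path is a centroid: each child subtree has size at most |C|/2, and fewer than |C|/2 vertices lie outside its own subtree. Record this vertex at the top of C, where all vertices of C read it, and delete it. Each level costs O(n log n) work and O(log n) depth. ∎

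## 3. The single-source routine

Let S ⊆ V. Suppose every v ∈ S has a tree T_v together with its centroid table. For s ∈ S, the following routine reads these trees and outputs a new tree T′_s.

**Merge(s)**

1. **Initialize.** List the vertices of S ∩ T_s as v₁, v₂, … in order of non-increasing depth in T_s. Set z(v_i) = (δ_s(v_i), i). All other labels are ∞.

2. For j = 0, 1, …, L, perform *stage j*:

   - **Jump.** In parallel, each vertex u with a finite label reads its current tag i. If c = c_j(T_{v_i}, u) is defined, u offers the label (δ_s(v_i) + δ_{v_i}(c), i) to c. Then each vertex keeps the minimum of its label and the offers it received.
   - **Relax.** Replace z by the pointwise minimum of z and Relax(z).

3. **Rebuild.** Let y(u) be the length part of z(u).

   - If y(s) ≠ 0, report a negative cycle and stop.
   - Apply one relaxation to the labels (y(x), x), and call the result (y′(u), p(u)).
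   - Give each u ≠ s with y(u) = y′(u) < ∞ the parent p(u).
   - Let T′_s consist of s and all vertices whose chain of parents ends at s. Set δ′_s = y on T′_s.

The saving over a matrix product is in the jump. Each vertex makes at most one offer per stage, however many trees contain it.

**Lemma 5.** On any graph, Merge(s) either correctly reports a negative cycle or returns a tree for s with its path lengths. It uses at most L+2 relaxations, plus O(n log² n) work and O(log² n) depth. Throughout steps 1 and 2 the following invariant holds:

> (I) If z(x) = (a,i), then a = δ_s(v_i) + ℓ(W) for some walk W from v_i to x.

*Proof.* For an initial label, W is empty. For an offer, W is a path in T_{v_i}. A relaxation appends one edge to W. This proves (I). In particular, every finite y(u) is the length of an s–u walk.

Labels never increase, and s starts with length 0. So y(s) ≠ 0 implies that some closed walk has length less than (0,0). That walk has negative weight and therefore contains a negative cycle.

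Otherwise, each parent pointer is an edge satisfying y(u) = y(p(u)) + ℓ(p(u)u). The second coordinate of y drops by one along each pointer, so the pointers form a forest. Since y(s) = 0, the path lengths in the tree rooted at s equal y.

A jump creates at most n offers, each by table lookup, and we resolve them by sorting. Step 1 is one sort. Step 3 is one relaxation and one root computation. The cost bound follows. ∎

**Lemma 6 (doubling).** Suppose G has no negative cycle, S is a g-skeleton, h ≥ g, and T_v is h-correct for every v ∈ S. Then T′_s is (2h−g+1)-correct for every s ∈ S.

*Proof.* Put h′ = 2h−g+1, and fix t with hop(s,t) ≤ h′. Parts (a)–(c) show that y(t) = d(s,t). Part (d) treats the rebuilt tree.

**(a) Choosing a tree that contains t.** Call an index i *good* if

$$\delta_s(v_i)+d(v_i,t)=d(s,t).$$

The index of s itself is good. Let i* be the smallest good index, and put v = v_{i*}. Taking second coordinates gives

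$$\mathrm{depth}_{T_s}(v)+\mathrm{hop}(v,t)=\mathrm{hop}(s,t).\tag{1}$$

We claim that hop(v,t) ≤ h. If hop(s,t) ≤ h, this follows from (1).

Otherwise, take the optimal s–t path given by the skeleton property. It contains a vertex v′ ∈ S that is exactly b edges from s, for some b with h−g+1 ≤ b ≤ h. Since T_s is h-correct, v′ lies in T_s and δ_s(v′) = d(s,v′). Thus v′ has depth b and its index is good. By the order chosen in step 1, v has depth at least b. Now (1) gives hop(v,t) ≤ h′ − (h−g+1) = h, proving the claim.

Since T_v is h-correct, t lies in T_v and δ_v(t) = d(v,t). Let P be the v–t path in T_v. For every x on P,

$$\delta_s(v)+\delta_v(x)+\ell(P[x,t])=d(s,t).\tag{2}$$

**(b) No label can beat this tree on P.** For x on P, define

$$z^*(x)=\bigl(\delta_s(v)+\delta_v(x),\ i^*\bigr).$$

We claim that z(x) ≥ z*(x) at all times. Let z(x) = (a,i). By (I), the triangle inequality and (2),

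$$a+\ell(P[x,t])\ \ge\ \delta_s(v_i)+d(v_i,t)\ \ge\ d(s,t)\ =\ \delta_s(v)+\delta_v(x)+\ell(P[x,t]).$$

Hence a ≥ δ_s(v) + δ_v(x). If equality holds, both inequalities above are tight. Then i is good, so i ≥ i*. This proves the claim.

Call x ∈ P *settled* when z(x) = z*(x). By the claim, x becomes settled as soon as it receives the label z*(x). Since labels never increase, it then stays settled.

**(c) The vertex t becomes settled.** Let C₀ ⊃ C₁ ⊃ … ⊃ C_q be the pieces of T_v that contain t, where C_j has level j. Then q ≤ L and t is the centroid of C_q. Let r_j be the top of C_j. It is an ancestor of t, so it lies on P.

We show by induction that, for each j ≤ q, r_j is settled at the start of stage j. For j = 0 we have r₀ = v, which is settled in step 1.

Suppose r_j is settled at the start of stage j, and let c be the centroid of C_j. The tag of r_j is i*, so r_j offers (δ_s(v) + δ_v(c), i*) to c. Therefore:

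> (∗) If c lies on P, then c is settled after the jump of stage j.

Let j < q. If r_{j+1} = r_j, there is nothing to prove. Otherwise the parent of r_{j+1} lies in C_j but not in C_{j+1}. Since C_{j+1} is a component of C_j − c, this parent must be c. So c lies on P and is settled by (∗). The relaxation of stage j then sends r_{j+1} the label

$$z^*(c)+\ell(c\,r_{j+1})=z^*(r_{j+1}),$$

which settles it. This completes the induction.

In stage q the centroid is t, so (∗) settles t. By (2), y(t) = d(s,t).

**(d) The rebuilt tree contains t.** We now know that y(t) = d(s,t) for all t with hop(s,t) ≤ h′. We prove that every such t lies in T′_s, by induction on hop(s,t). The case t = s is trivial.

Let t ≠ s, and let x precede t on an optimal s–t path. Then y(x) = d(s,x), so y′(t) ≤ d(s,t). Also y′(t) is the length of an s–t walk. Hence y′(t) = d(s,t) = y(t), and t receives a parent p with y(p) + ℓ(pt) = d(s,t).

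Since y(p) is the length of an s–p walk, this forces y(p) = d(s,p) and hop(s,p) = hop(s,t) − 1. By induction p lies in T′_s. So t does too, and δ′_s(t) = y(t) = d(s,t). ∎

Part (b) uses the fact that P is part of a globally optimal path. This is why Merge avoids computing a general min-plus product. It makes no optimality promise for the remaining vertices, and none is needed.

## 4. Running the copies in lockstep

A *phase* does the following:

1. Compute the centroid table of T_v for all v ∈ S in parallel.
2. Run Merge(s) for all s ∈ S in parallel, each copy with its own labels.
3. Replace every T_s by T′_s.

**Proposition 7.** Suppose a relaxation costs work R and depth Δ. On any graph, ⌈log₂ n⌉ phases cost O(|S|(R log² n + n log³ n)) work and O(Δ log² n + log³ n) depth.

If G has no negative cycle, S is a g-skeleton and the initial trees are g-correct, then each final tree T_s contains an optimal path to every vertex reachable from s.

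*Proof.* The costs follow from Lemmas 4 and 5.

Put h_i = g − 1 + 2^i. Then h₀ = g and h_{i+1} = 2h_i − g + 1. By Lemma 6, the trees are h_i-correct after i phases. For i = ⌈log₂ n⌉ we have h_i ≥ n, and every optimal path has fewer than n edges. ∎

**Proof of Theorem 2.** Take S = V and g = 1. Let the initial tree T_s be the star of edges from s to its out-neighbors other than s. It is obtained by one relaxation of the vector that has length 0 at s and ∞ elsewhere. If G has no negative cycle, this star is 1-correct.

Run ⌈log₂ n⌉ phases. If a copy reports a negative cycle, the report is correct by Lemma 5.

Otherwise, extend each δ_s by ∞ outside T_s. With one more relaxation per source, test whether

$$\delta_s(u)\le\delta_s(x)+\ell(xu)\qquad\text{for all } s\in V \text{ and } xu\in E.\tag{3}$$

If G has no negative cycle, Proposition 7 gives δ_s = d(s,·), so (3) holds.

Conversely, suppose (3) holds. Let C be any cycle and s a vertex on it. Since δ_s(s) = 0, applying (3) along C shows that δ_s is finite on C. Summing (3) around C gives ℓ(C) ≥ 0, and hence w(C) ≥ 0.

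So (3) fails exactly when G has a negative cycle. If it holds, we output the trees and the first coordinates of their path lengths. The costs are those of Proposition 7 with |S| = n. ∎

**Proof of Theorem 1.** Sort the edges by head, and apply Theorem 2 with R = O(m+n) and Δ = O(log n). ∎

**Proof of Theorem 3.** Let S consist of the sources and a random sample that contains each vertex independently with probability k/n. By a Chernoff bound, |S| = O(k + log n) with high probability.

Put g = ⌈α(n/k) ln n⌉ for a constant α > 3, and fix one optimal path for each reachable pair. These paths contain at most n³ blocks of g consecutive vertices. A given block avoids S with probability at most (1−k/n)^g ≤ n^{−α}. So S is a g-skeleton with probability at least 1 − n^{3−α}.

From every v ∈ S, run g levels of parallel breadth-first search. Each search scans each edge at most once and removes duplicates by sorting, so it costs Õ(m) work and Õ(g) depth. The resulting trees are g-correct. Proposition 7 completes them with Õ(|S|m) further work and polylogarithmic further depth. ∎

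**An output-sensitive bound.** In Theorem 1, the copy for s labels only vertices reachable from s. Let m_s be the number of edges leaving such vertices. Store trees, tables and finite labels as sorted lists, perform lookups by binary search, and relax only the edges leaving labelled vertices. The depth remains polylogarithmic, and the work becomes Õ(n + Σ_s m_s).

For bounded out-degree this is Õ(N), where N is the size of the transitive closure. On such graphs we therefore compute the whole closure in near-optimal work, compared with Õ(N^{ω/2}) for one source in [KP26].

## 5. Applications

### Minimum ratio cycles

Give each edge a real cost γ(e) and a time τ(e) > 0, and assume that G has a cycle. The *minimum ratio cycle* problem asks for a cycle attaining λ* = min_C γ(C)/τ(C). The case τ ≡ 1 is the *minimum mean cycle* problem.

Bringmann, Hansen and Krinninger [BHK17] gave a strongly polynomial Õ(m^{3/4}n^{3/2})-time algorithm using Megiddo's parametric search [Meg83]. Recent sequential shortest-path algorithms [HLLZ26b] can also speed up the tests in such a search, so the main point of the next result is its depth.

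**Corollary 8.** A minimum ratio cycle can be found deterministically with Õ(mn) arithmetic operations and polylogarithmic depth.

*Proof.* We use parametric search. The weights w_λ = γ − λτ admit a negative cycle exactly when λ > λ*. Theorem 1 tests this for any given λ.

Maintain numbers lo ≤ λ* < hi. Initially lo = min_e γ(e)/τ(e) and hi = 1 + max_e γ(e)/τ(e). Simulate the algorithm of Theorem 1 on w_λ with λ symbolic, so that every real it computes is an affine function of λ.

In one parallel step, each comparison is either independent of λ or has a single critical value. Sort the critical values in (lo,hi) and binary search among them. After O(log n) tests, the interval has shrunk so that no critical value lies strictly inside it. Every comparison of the step now has the same outcome for all λ ∈ (lo,hi), and the simulation proceeds. There are O(log³ n) steps and thus O(log⁴ n) tests in total.

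The completed run is valid for every λ in the final open interval. This interval contains values above λ*, so the run reports a negative cycle. Hence every value in the interval exceeds λ*, which gives lo = λ*.

Finally, apply Theorem 1 to w_{λ*}. These weights have no negative cycle, but they have a cycle of weight zero. So some edge xu satisfies w_{λ*}(xu) + dist(u,x) = 0. This edge and the u–x path in T_u form a cycle of ratio λ*. ∎

### Planar graphs

In a recursive separator decomposition of a planar digraph, the *dense distance graph* of a region is the complete digraph on its boundary vertices, weighted by distances inside the region [FR06]. *DDG-APSP* is the APSP problem, including negative cycle detection, on the union of two such graphs with b boundary vertices in total.

We use two results of Karczmarz and Sankowski [KS21, Sections 1.3 and 4], which build on Fakcharoenphol and Rao [FR06].

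- **(F1)** A Bellman–Ford step on such a union takes Õ(b) work and polylogarithmic depth. It is performed by finding column minima of Monge matrices.
- **(F2)** Suppose DDG-APSP can be solved with work W(b) = Ω(b²) and depth Õ(D). Then, on n-vertex planar graphs, negative cycle detection with real weights, feasible flow and bipartite perfect matching can be solved with Õ(n + W(√n)) work and Õ(D) depth. Moreover, minimum mean and minimum ratio cycles can be found by parametric search in strongly polynomial time Õ(nD + W(√n)).

They achieve W(b) = Õ(b² + (b/D)³). This gives depth Õ(n^{1/6}) at near-linear work for the first three problems, and time Õ(n^{9/8}) for the cycle problems.

**Corollary 9.** In planar graphs, negative cycle detection with real weights, feasible flow and bipartite perfect matching can be solved with Õ(n) work and polylogarithmic depth. Minimum mean and minimum ratio cycles can be found in strongly polynomial Õ(n) time.

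*Proof.* We first check that (F1) supports our tagged labels. Regard a label ((a,h),i) as the real number a + hη + iη², where η > 0 is sufficiently small. The column-minimum computation compares only quantities of the form "label of x plus w(xu)". For small η these comparisons agree with the lexicographic order, so we can answer them without choosing η. Every edge adds the same amount, 1, to the hop coordinate, so we add it after taking the minima.

Thus a relaxation costs Õ(b) work and polylogarithmic depth. Theorem 2 then solves DDG-APSP with Õ(b²) work and polylogarithmic depth. It uses only additions and comparisons of weights, as parametric search requires. Apply (F2) with D = 1. ∎

## 6. What remains open

Theorem 1 determines the work needed for polylogarithmic-depth APSP and transitive closure on graphs with Õ(n) edges, up to logarithmic factors. It does not give near-linear work for a single source in general digraphs. That problem remains open.
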